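# Capping the Weights to Obtain a Dimension-Independent, Parallel, and Accelerated Positive LP Solver

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the approximate solution of packing and covering linear programs, or positive LPs. Since Luby and Nisan, such programs have been solved with work that is independent of the numerical values in the input. The number of passes over the constraint matrix, however, grows logarithmically with its dimensions. The recent solver of Diakonikolas and Kornowski, for example, makes $O(\log n\cdot\log(mn/\varepsilon)/\varepsilon)$ passes.

We remove this dependence while keeping the accelerated rate. Given a positive LP with $N$ nonzero entries, our deterministic algorithm returns $(1\pm\varepsilon)$-approximate packing and covering solutions using
$$O\big(N\cdot\varepsilon^{-1}\log(1/\varepsilon)\big)$$
work and $\varepsilon^{-2}\,\mathrm{polylog}(N/\varepsilon)$ depth. This is the bound that Duan and Pettie proved, sequentially, for weighted matching. For fixed $\varepsilon$ the work is linear, hence optimal, and the same holds for positive SDPs with blocks of bounded size.

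The algorithm caps every multiplicative weight at $\mathrm{poly}(1/\varepsilon)$ times its initial value, and solves recursively for the few rows and columns that reach the cap.

## 1 Introduction

Positive LPs include the relaxations of set cover, hypergraph matching and generalized assignment, as well as zero-sum games with nonnegative payoffs. They are also the diagonal case of positive SDPs. On large instances one accepts a small relative error, and the aim is a running time as close as possible to the time needed to read the input.

**Positive LP.** Given $A\in\mathbb R_{\ge0}^{m\times n}$ with no zero row or column, we consider the pair

$$\text{Packing LP:}\quad \max_{x\ge0}\{\|x\| : Ax\le \mathbb 1\},\tag{1.1}$$
$$\text{Covering LP:}\quad \min_{y\ge0}\{\|y\| : A^Ty\ge \mathbb 1\}.\tag{1.2}$$

Throughout, $\|\cdot\|$ is the $\ell_1$ norm and $\log$ is base 2. Positive objective coefficients and right-hand sides can be absorbed by scaling. Both programs have the same optimum $\mathsf{OPT}$. The *gap* of a feasible pair is $\|y\|-\|x\|$. We call $(Ax)_i$ the *load* of row $i$ and $(A^Ty)_j$ the *price* of column $j$. Column $j$ has $d_j$ nonzero entries, row $i$ has $e_i$, and $N=\sum_jd_j=\sum_ie_i$.

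Arithmetic operations and comparisons on real numbers have unit cost. Depth refers to the CREW PRAM. The nonzero entries are listed both by rows and by columns, with pointers between the two lists.

**History.** Luby and Nisan [12] gave the first solver whose running time does not depend on the *width*, that is, on the magnitudes of the entries. Allen-Zhu and Orecchia [2] improved its dependence on $\varepsilon$ through an optimization viewpoint, which Allen-Zhu, Lee and Orecchia [1] carried over to positive SDPs. The rate $1/\varepsilon$ was reached sequentially in [3, 19], and in parallel by Diakonikolas and Kornowski [7]. The last paper also proves that a deterministic algorithm accessing $A$ only through matrix-vector products needs $\Omega(\varepsilon^{-1}\log(1/\varepsilon))$ of them.

| Paper | Work | Polylog depth | Deterministic |
|---|---|---|---|
| [12] | $N\log^2N/\varepsilon^4$ | yes | yes |
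| [2] | $N\log^2(N/\varepsilon)/\varepsilon^3$ | yes | yes |
| [13] | $N\,\mathrm{polylog}(N/\varepsilon)/\varepsilon^2$ | yes | yes |
| [20] | $N\log N/\varepsilon^2$ | no | yes |
| [11] | $N+(m+n)\log N/\varepsilon^2$ | no | no |
| [3, 19] | $N\,\mathrm{polylog}(N/\varepsilon)/\varepsilon$ | no | no |
| [7] | $N\log^2(N/\varepsilon)/\varepsilon$, plus work on vectors | yes | yes |
| **[this paper]** | $N\log(1/\varepsilon)/\varepsilon$ | yes | yes |

Table 1: Width-independent solvers for positive LPs. The depth column refers to fixed $\varepsilon$.

On sparse matrices, each earlier bound in Table 1 exceeds the input size by a factor of at least $\log N$. The solver of Koufogiannakis and Young [11] runs in linear time only when the matrix is dense enough, and it remains faster than ours on very dense matrices. Linear bounds are known for special structure. Duan and Pettie [8] approximate maximum weight matching in time $O(N\varepsilon^{-1}\log(1/\varepsilon))$. Ghaffari and Jiang [9] approximate fractional set cover within a logarithmic factor, with linear work and polylogarithmic depth.

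**This Paper.** We solve every positive LP with $O(N\varepsilon^{-1}\log(1/\varepsilon))$ work (Theorem 3.1). The work per nonzero entry is thus independent of the dimensions as well as of the width. Up to a constant, it equals the cost of the $\varepsilon^{-1}\log(1/\varepsilon)$ matrix-vector products in the lower bound of [7]. Our algorithm reads individual entries, so that lower bound is a benchmark for it and does not formally apply.

**Our Techniques.** We first recall where the logarithms come from.

*The usual argument.* A multiplicative weights method, such as that of [16], gives each constraint a weight that grows while the constraint is violated. The total violation of a constraint is bounded by the logarithm of the growth of its weight. A weight may have to grow from a $1/N$ share of the total to a constant share, and this costs a factor $\log N$.

*Our ideas.* We start each weight proportional to the *number of nonzero entries* in its row or column, and let it grow by a factor of only $K=\mathrm{poly}(1/\varepsilon)$. A row or column that reaches this cap becomes *hard*, and its constraint is enforced exactly from then on. The total weight stays $O(\log K)$. Hence the hard rows and columns contain only an $O(\log K/K)$ fraction of the nonzero entries, and each iteration can afford a recursive call on them.

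To obtain the rate $1/\varepsilon$ we take proximal steps of constant length. Such steps need the loads and prices induced by the weights to be bounded by constants. We enforce this by *trimming*. Overpriced columns sit out the iteration. Overloaded rows have their weights doubled, and the columns in those rows give up weight in return. This exchange costs nothing in our potential function, and its work amortizes to one pass per iteration.

Several ingredients have precedents. Setting aside the constraints that are violated too often recalls Clarkson's algorithms [5], and shrinking an instance to remove logarithms recalls [10]. The proximal step is of extragradient type [15, 18]. The doubling in the trimming step resembles parallel greedy set cover [4], and the special treatment of overpriced columns goes back to the gradient truncation of [2]. Our search for the scale of $\mathsf{OPT}$ uses prune and search [14].

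**Conclusion.** The logarithms of the dimension in positive LP solvers are unnecessary, even for accelerated and parallel ones. We do not treat mixed packing-covering programs, and our result covers positive SDPs only when their blocks have bounded size. For a single large block, the covering SDP contains the top eigenvector problem, where a logarithmic number of matrix-vector products is necessary [17]. We have not tried to optimize constants, and ours are large.

### 1.1 Roadmap

Section 2 collects the inequalities that we need. Section 3 presents the algorithm and the main theorem, and Section 4 describes the program solved in each iteration. Section 5 proves convergence. Section 6 bounds the work and the depth.

## 2 A Quadratic Substitute for the Exponential

Write $a_+=\max\{a,0\}$, and define
$$\psi(a)=\begin{cases}a+a^2,&a\ge-1/2,\\-1/4,&a<-1/2.\end{cases}$$
This function is convex, its derivative $\psi'(a)=(1+2a)_+$ is 2-Lipschitz, and
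$$1+\psi(a)\ge e^a\qquad\text{for all }a\le1.\tag{2.1}$$
For $w>0$, $x\ge0$ and $a\in\mathbb R$, let
$$D(w;x)=\frac{(x-w)^2}{4w},\qquad E(w;x,a)=w\psi(a)-xa+D(w;x).$$
The quantity $E$ measures how far $x$ is from maximizing $xa-D(w;x)$.

**Lemma 2.1.** *Let $\hat x=w\psi'(a)$.*

*(a) $E(w;\hat x,a)=0$, and $E(w;x,a)\ge(x-\hat x)^2/(4w)$ for all $x\ge 0$.*

*(b) $E(w;x,a')\le2E(w;x,a)+2w(a'-a)^2$ for all $a'$.*

**Lemma 2.2.** *Let $S$ be a nonnegative matrix, and let $w,z$ be positive vectors with $Sw\le6\cdot\mathbb 1$ and $S^Tz\le2\cdot\mathbb 1$. Then for all $x,y\ge0$,*
$$\sum_jw_j\big(S^T(y-z)\big)_j^2\le48\sum_iD(z_i;y_i),\qquad\sum_iz_i\big(S(x-w)\big)_i^2\le48\sum_jD(w_j;x_j).$$

Both proofs are in Appendix A.

## 3 Our Algorithm

The core routine assumes $\mathsf{OPT}\le1$ and achieves a small additive gap. Section 6 removes this assumption. The routine maintains column weights $w$, row weights $z$, a set $J$ of hard columns and a set $I$ of hard rows. The remaining rows and columns are *soft*, and $O$ denotes the set of soft rows.

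---
**Algorithm 1** `CappedSolver`$(A,\delta,L)$

**Input:** $A$ with $\mathsf{OPT}\le1$; $\delta\le1/20$ with $1/\delta$ an integer; an integer $L\ge2$.

1. Set $\eta=1/10$, $K=2^{L-2}$, $T=L/\delta$, $u_j=d_j/N$ and $v_i=e_i/N$.
2. Set $w\leftarrow u$, $z\leftarrow v$ and $I,J\leftarrow\emptyset$.
3. For $t=1,\dots,T$:
   - (a) Set $z_i\leftarrow z_i+\delta v_i$ for all $i\in O$.
   - (b) Run `Trim`, obtaining $\Lambda,q,q'$.
   - (c) Run `ProxStep` (Section 4), which updates $w,z$ and returns $x^{(t)},y'$.
   - (d) Set $y^{(t)}=q+q'+y'$.
   - (e) Add to $J$ every column with $w_j>Ku_j$.
4. Return $\bar x=\frac1{T+10L}\sum_tx^{(t)}$ and $\bar y=\frac1{T-10L}\sum_ty^{(t)}$.

---
**Algorithm 2** `Trim`

1. Set $q,q'\leftarrow0$ and $\Lambda\leftarrow\{j\notin J:\sum_{i\in O}A_{ij}z_i<2\}$. The columns in $\Lambda$ are called *awake*.
2. While $R=\{i\in O: z_i\le Kv_i\text{ and }\sum_{j\in\Lambda}A_{ij}w_j>6\}$ is nonempty:
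   - (a) For $j\in\Lambda$, set $w_j\leftarrow w_j\big(1-\frac14\sum_{i\in R}A_{ij}z_i\big)$.
   - (b) For $i\in R$, set $q_i\leftarrow q_i+5z_i$ and then $z_i\leftarrow2z_i$.
   - (c) Remove from $\Lambda$ every $j$ with $\sum_{i\in O}A_{ij}z_i\ge2$.
3. For each $i\in O$ with $z_i>Kv_i$, set $z_i\leftarrow z_i/2$ and then $q'_i\leftarrow z_i$, and move $i$ from $O$ to $I$.

---

The weights of hard rows and columns never change again. Our results are as follows.

> **Theorem 3.1** (Positive LP). *There is a deterministic algorithm that, given $A$ and $\varepsilon\in(0,1/2]$, returns feasible solutions $x$ of (1.1) and $y$ of (1.2) with $\|y\|-\|x\|\le\varepsilon\,\mathsf{OPT}$. It uses*
> - *$O(N\varepsilon^{-1}\log(1/\varepsilon))$ work, and*
> - *$\varepsilon^{-2}\log^{O(1)}(N/\varepsilon)$ depth.*

**Corollary 3.2** (Block-diagonal positive SDP). *Fix $b$. Let $A_1,\dots,A_n$ be nonzero PSD matrices with a common block-diagonal structure, blocks of size at most $b$, and $N$ nonzero blocks in total. Then*
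$$\max_{x\ge0}\Big\{\|x\|:\sum_jx_jA_j\preceq \mathrm{Id}\Big\}\qquad\text{and}\qquad\min_{Y\succeq0}\{\operatorname{Tr}Y:\operatorname{Tr}(A_jY)\ge1\ \ \forall j\}$$
*can be solved deterministically within factors $1\pm O(\varepsilon)$, with $O_b(N\varepsilon^{-(b+1)/2}\log(1/\varepsilon))$ work and $\mathrm{poly}(\log N,1/\varepsilon)$ depth.*

## 4 The Proximal Program

Consider the state just after `Trim`. Let $S$ be the submatrix of $A$ with rows $O$ and columns $\Lambda$, and put
$$\sigma=Sw,\qquad p=S^Tz.$$
Here $w$ and $z$ are restricted to $\Lambda$ and $O$. By the rules of `Trim`,
$$\sigma\le6\cdot\mathbb 1,\qquad p\le2\cdot\mathbb 1.\tag{4.1}$$
The program below sees $S$ only through $\sigma$ and $p$.

**Definition 4.1.** The *proximal program* has variables $x_j\ge0$ for $j\in J$, $x_j\in[0,1.2w_j]$ for $j\in\Lambda$, and $s_i\in[0,1]$ for $i\in O$. All other $x_j$ are zero. Writing $h_i=\sum_{j\in J}A_{ij}x_j$, it is
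$$\max\ \ \eta\sum_{j\in J}x_j+\sum_{j\in\Lambda}f_j(x_j)+\sum_{i\in O}g_i(s_i)\qquad\text{s.t.}\quad(Ax)_i\le1\ \ (i\in I),\qquad h_i+s_i\le1\ \ (i\in O),$$
where
$$f_j(x)=\eta(1-p_j)x-D(w_j;x),\qquad g_i(s)=-z_i\,\psi\big(\eta(\sigma_i-s)\big).$$

A *dual solution* is a vector $\lambda\in\mathbb R^m_{\ge0}$ with $(A^T\lambda)_j\ge1$ for all $j\in J$. With $\pi_j=\sum_{i\in I}A_{ij}\lambda_i$, its Lagrangian value is
$$\eta\|\lambda\|+\sum_{j\in\Lambda}\ \max_{0\le x\le1.2w_j}\big[f_j(x)-\eta\pi_jx\big]+\sum_{i\in O}\ \max_{0\le s\le1}\big[g_i(s)-\eta\lambda_is\big].$$
We write $\Gamma$ for this value minus the objective value of a feasible $(x,s)$.

---
**Algorithm 3** `ProxStep`

1. Find a feasible $(x,s)$ and a dual solution $\lambda$ with $\Gamma\le\delta/2$. Raise each $s_i$ to $1-h_i$.
2. For $i\in O$, let $\tilde y_i$ be the point of $\big[z_i\psi'(\eta(\sigma_i-1)),\,z_i\psi'(\eta\sigma_i)\big]$ nearest to $\lambda_i$.
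3. Set $y'_i=\lambda_i$ for $i\in I$, and $y'_i=\max\{\lambda_i,\tilde y_i\}$ for $i\in O$.
4. For $j\in\Lambda$, set $a_j=\eta\big(1-\pi_j-(S^T\tilde y)_j\big)$ and $w_j\leftarrow w_j(1+\psi(a_j))$.
5. For $i\in O$, set $b_i=\eta\big((Ax)_i-1\big)$ and $z_i\leftarrow z_i(1+\psi(b_i))$.
6. Return $x$ and $y'$.

---

Since $g_i$ is increasing, raising $s_i$ in Line 1 does not increase $\Gamma$. The gap splits into nonnegative parts, where the weights are those before the update.

**Proposition 4.2.** *Let $a^0_j=\eta(1-\pi_j-p_j)$ and $b^0_i=\eta(h_i+\sigma_i-1)$. Then*
$$\Gamma=C+\sum_{j\in\Lambda}E(w_j;x_j,a_j^0)+\sum_{i\in O}E(z_i;\tilde y_i,b_i^0),$$
*where $C\ge0$ is given by*
$$\frac C\eta=\sum_{i\in I}\lambda_i\big(1-(Ax)_i\big)+\sum_{j\in J}x_j\big((A^T\lambda)_j-1\big)+\sum_{i\in O}\big[(\lambda_i-\tilde y_i)_+(1-h_i)+(\tilde y_i-\lambda_i)_+h_i\big].$$

Line 1 is carried out by solving a much smaller positive LP, which we call the *inner LP*.

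**Lemma 4.3.** *Suppose that $\|w\|+\|z\|\le5L$.*

*(a) The hard rows and columns together contain at most $40LN/2^L$ nonzero entries.*

*(b) Line 1 of `ProxStep` reduces to finding a feasible pair of gap at most $\delta/4$ for a positive LP whose optimum is at most $4L$ and whose number of nonzero entries is*
$$N'\le\frac{1800L^2}{\delta\,2^L}\,N .$$
*The reduction takes $O(N+N')$ work and $O(\log(2N+N'))$ depth. If there are no hard rows or columns, the inner LP is empty.*

Both statements are proved in Appendix B.

## 5 Convergence Analysis

Our potential function is the total weight $\Phi=\|w\|+\|z\|$, including the weights of hard rows and columns. It is $2$ at the start. The symbol $\Delta$ denotes the change of a quantity during the step under discussion.

**Step I: Trimming.** The weight released by `Trim` pays for the dual vectors that it creates.

> **Lemma 5.1** (Trimming). *A call to `Trim` keeps all weights positive, and:*
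>
> *(a) $\Delta\Phi\le-\eta\|q+q'\|$.*
>
> *(b) $\Delta\ln w_j\ge-\eta(A^Tq)_j$ for every column $j$.*
>
> *(c) At the end, every $j\notin J\cup\Lambda$ satisfies $(A^Tq')_j+\frac12\sum_{i\in O}A_{ij}z_i\ge1$.*

*Proof.* Consider one round of the loop, and write $z_R$ for the weights on $R$ at its start. For an awake column let $r_j=\sum_{i\in R}A_{ij}z_i$, so that $r_j<2$. The column weights drop in total by
$$\frac14\sum_{j\in\Lambda}w_jr_j=\frac14\sum_{i\in R}z_i\sum_{j\in\Lambda}A_{ij}w_j\ge\frac32\|z_R\|.$$
The row weights rise by $\|z_R\|$. Hence $\Delta\Phi\le-\frac12\|z_R\|=-\eta\|\Delta q\|$. In Line 3, $\Phi$ drops by $\|q'\|$. This proves (a).

Since $r_j/4<1/2$, we have $\ln(1-r_j/4)\ge-r_j/2=-\eta(A^T\Delta q)_j$, which gives (b).

Row weights only grow inside the loop. So when the loop ends, each soft column outside $\Lambda$ has $\sum_{i\in O}A_{ij}z_i\ge2$. Line 3 stores half of the weight of every newly hard row in $q'$, which gives (c). ∎

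**Step II: The Proximal Step.** The next lemma has no error term of second order in $\eta$. This is the source of the rate $1/\varepsilon$.

> **Lemma 5.2** (Proximal Step). *A call to `ProxStep` satisfies:*
>
> *(a) $\Delta\Phi\le\eta(\|x\|-\|y'\|)+\delta$.*
>
> *(b) $\Delta\ln w_j\ge\eta(1-(A^Ty')_j)$ for $j\in\Lambda$, and $\Delta\ln z_i\ge\eta((Ax)_i-1)$ for $i\in O$. Every weight changes by a factor in $[1/2,3]$.*
>
> *(c) $(A^Ty')_j\ge1$ for $j\in J$, and $(Ax)_i\le1$ for $i\in I$. For $i\in O$, $y'_i$ is at least half the value of $z_i$ before the update.*

We prove it in Section 5.1.

**Step III: Coupling.** The caps bound the total violation of every constraint. Weak duality then bounds the potential.

> **Lemma 5.3** (Coupling). *For every $t\le T$,*
> $$\sum_{\tau\le t}Ax^{(\tau)}\le(t+10L)\mathbb 1,\qquad\sum_{\tau\le t}A^Ty^{(\tau)}\ge(t-10L)\mathbb 1,\tag{5.1}$$
> *and after iteration $t$,*
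> $$\Phi\le2+\eta\sum_{\tau\le t}\big(\|x^{(\tau)}\|-\|y^{(\tau)}\|\big)+2\delta t\le2+2L+2\delta t.\tag{5.2}$$

*Proof.* A weight is doubled, or updated by `ProxStep`, only when it is at most its cap $Ku_j$ or $Kv_i$. Therefore $w_j\le4Ku_j$ and $z_i\le4Kv_i$ at all times. Note that $\ln(4K)\le L$.

Fix a row $i$. The iterations in which it is soft during `ProxStep` form a prefix. Over this prefix, every other operation only increases $z_i$. By Lemma 5.2(b), the sum of $\eta((Ax^{(\tau)})_i-1)$ over the prefix is at most $\ln(4K)\le L$. In later iterations the load is at most 1. This proves the first half of (5.1).

Fix a column $j$ and an iteration $\tau$ that begins with $j\notin J$. We claim that over this iteration
$$\Delta\ln w_j\ge\eta\big(1-(A^Ty^{(\tau)})_j\big).$$
If $j$ is awake when `Trim` ends, add Lemma 5.1(b) to Lemma 5.2(b). Otherwise `ProxStep` leaves $w_j$ unchanged. In that case $(A^T(q'+y'))_j\ge1$ by Lemmas 5.1(c) and 5.2(c), and the claim follows from Lemma 5.1(b). The left-hand sides sum to at most $L$. Once $j$ is hard, its price is at least 1 in every iteration. This proves the second half of (5.1).

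Line 3(a) of Algorithm 1 adds at most $\delta$ to $\Phi$. Together with Lemmas 5.1(a) and 5.2(a), this gives the first inequality of (5.2). By (5.1),
$$\sum_{\tau\le t}\|x^{(\tau)}\|\le(t+10L)\mathsf{OPT},\qquad\sum_{\tau\le t}\|y^{(\tau)}\|\ge(t-10L)\mathsf{OPT}.$$
Since $\mathsf{OPT}\le1$ and $\eta=1/10$, the second inequality of (5.2) follows. ∎

**Putting Everything Together.**

> **Theorem 5.4.** *Every call to `ProxStep` begins with $\Phi\le5L$. The output $(\bar x,\bar y)$ of `CappedSolver` is feasible and has gap at most $100\delta$.*

*Proof.* Apply (5.2) to the first $t-1$ iterations, and then Lemma 5.1(a). The $t$-th call begins with
$$\Phi\le2+2L+2\delta T=2+4L\le5L.$$
By induction on $t$, Lemma 4.3 therefore applies to every call.

Feasibility follows from (5.1). Since $\Phi\ge0$, the first inequality of (5.2) gives
$$(T-10L)\|\bar y\|-(T+10L)\|\bar x\|\le10(2+2L)\le30L.$$
As $\|\bar x\|\le1$, the gap is at most $50L/(T-10L)\le100\delta$. ∎

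### 5.1 The Proximal Step Lemma

*Proof of Lemma 5.2.* Part (c) follows from feasibility, from $y'\ge\lambda$, and from $\tilde y_i\ge z_i\psi'(-\eta)=0.8z_i$.

For (b), note that $\eta(1-(A^Ty')_j)\le a_j\le0.1$. By (4.1), a soft row has load at most $h_i+1.2\sigma_i\le8.2$, so $b_i\in[-0.1,0.72]$. Now apply (2.1) and the definition of $\psi$.

For (a), all weights below are those before the update. Sums over $j$ range over $\Lambda$, and sums over $i$ range over $O$. Let $D_w=\sum_jD(w_j;x_j)$ and $D_z=\sum_iD(z_i;\tilde y_i)$. By the definition of $E$,
$$\begin{aligned}\Delta\Phi&=\sum_jw_j\psi(a_j)+\sum_iz_i\psi(b_i)\\&=\sum_jx_ja_j+\sum_i\tilde y_ib_i+\sum_jE(w_j;x_j,a_j)+\sum_iE(z_i;\tilde y_i,b_i)-D_w-D_z.\end{aligned}\tag{5.3}$$

In the first two sums of the second line, the terms involving $S$ cancel:
$$\frac1\eta\Big(\sum_jx_ja_j+\sum_i\tilde y_ib_i\Big)=\sum_j(1-\pi_j)x_j+\sum_i\tilde y_i(h_i-1).$$
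Expanding the formula in Proposition 4.2 gives
$$\frac C\eta=\sum_{k\in I}\lambda_k+\sum_i(\lambda_i-\tilde y_i)_+-\sum_{k\in J}x_k-\sum_j\pi_jx_j+\sum_i\tilde y_ih_i .$$
Since $y'_i=\tilde y_i+(\lambda_i-\tilde y_i)_+$ on $O$, these two identities yield
$$\sum_jx_ja_j+\sum_i\tilde y_ib_i=\eta(\|x\|-\|y'\|)+C.\tag{5.4}$$

Next, $a-a^0=-\eta S^T(\tilde y-z)$ and $b-b^0=\eta S(x-w)$, with $x$ restricted to $\Lambda$. Lemma 2.1(b), Proposition 4.2, and Lemma 2.2 with (4.1) give
$$\sum_jE(w_j;x_j,a_j)+\sum_iE(z_i;\tilde y_i,b_i)\le2(\Gamma-C)+96\eta^2(D_z+D_w).\tag{5.5}$$
Substitute (5.4) and (5.5) into (5.3). Since $96\eta^2<1$, $C\ge0$ and $2\Gamma\le\delta$, part (a) follows. ∎

## 6 Running Time Analysis

A single call to `Trim` can take many rounds, but its work amortizes.

**Lemma 6.1.** *Apart from constructing and solving its $T$ inner LPs, `CappedSolver` uses $O(NT)$ work and $O\big(T(L+\log(1/\delta))\log(2N)\big)$ depth.*

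*Proof.* Outside the loop of `Trim`, an iteration takes $O(N)$ work and $O(\log(2N))$ depth.

Within one call, $w$ and $\Lambda$ only shrink, so the set $R$ only shrinks. A round involves only the nonzero entries in the rows of $R$. We keep these entries in two compact lists, ordered by rows and by columns, and filter the lists by prefix sums after each round. A round then takes $O(\sum_{i\in R}e_i)$ work and $O(\log(2N))$ depth.

While row $i$ is soft, $z_i$ falls by a factor of at most 2 per iteration. It starts at $v_i$ and never exceeds $2^Lv_i$. So it is doubled at most $L+T\le2T$ times in the entire run, and all rounds together take $O(NT)$ work.

Finally, each call starts with $z_i\ge\delta v_i$ for $i\in O$. It therefore has at most $\log(K/\delta)+1$ rounds. ∎

If the cap is high enough, nothing ever becomes hard. Indeed, for $L=2\lceil\log N\rceil+10$ the bound in Lemma 4.3(a) is less than 1. This gives the base case of our recursion.

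**Corollary 6.2.** *If $\mathsf{OPT}\le1$, a feasible pair of gap at most $100\delta$ can be found with $O(N\log(2N)/\delta)$ work and $\delta^{-1}\log^{O(1)}(N/\delta)$ depth.*

With a low cap, the dimension disappears from the work.

> **Theorem 6.3** (Additive Solver). *Let $\delta=2^{-k}$ for an integer $k\ge20$. If $\mathsf{OPT}\le1$, a feasible pair of gap at most $100\delta$ can be found with $O(Nk/\delta)$ work and $\delta^{-2}\log^{O(1)}(N/\delta)$ depth.*

*Proof.* Run `CappedSolver` with $L=5k$, so that $T=5k/\delta$. Each inner LP has
$$N'\le45000\,k^2\delta^4N<N$$
nonzero entries and optimum at most $20k$. After scaling it to have optimum at most 1, we need a gap of at most $\delta/(80k)$. We show by induction on $N$ that the total work is at most $c_1Nk/\delta$, for an absolute constant $c_1$.

*Case 1: $\delta\log(2N)\le1$.* Solve the inner LPs by Corollary 6.2, with accuracy parameter $\delta/(8000k)$. Each takes $O(N'k/\delta^2)=O(N)$ work. By Lemma 6.1, the total work is $O(NT)$ and the depth is $\delta^{-2}\log^{O(1)}(N/\delta)$.

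*Case 2: $\delta\log(2N)>1$.* Solve the inner LPs recursively with accuracy parameter $\delta^2$. This is accurate enough, because $8000k\le2^k$. By induction, each inner LP takes work at most
$$c_1N'\cdot\frac{2k}{\delta^2}\le90000\,k^3\delta^2\cdot c_1N\le\frac{c_1N}{10}.$$
The total work is at most $T(c_0N+c_1N/10)$ for an absolute constant $c_0$. This is at most $c_1Nk/\delta$ once $c_1\ge10c_0$.

It remains to bound the depth in Case 2. The accuracy parameters along a branch of the recursion are $\delta_i=\delta^{2^i}$. Suppose that Case 1 first occurs at level $\ell$. Then $\delta_\ell=\delta_{\ell-1}^2>\log^{-2}(2N)$, so that level has depth $\log^{O(1)}N$. Level $i<\ell$ makes at most $\delta_i^{-2}$ sequential calls, and
$$\prod_{i<\ell}\delta_i^{-2}\le\delta_\ell^{-2}\le\log^4(2N).$$
Hence the depth is $\log^{O(1)}N$. Branches that end earlier, at an empty inner LP, obey the same bound. ∎

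By scaling, any known bound $U\ge\mathsf{OPT}$ lets us reach gap $\varepsilon U$ with $O(N\varepsilon^{-1}\log(1/\varepsilon))$ work. We still need a good value of $U$, and a binary search for it would not take linear work. The following lemma is proved in Appendix C.

**Lemma 6.4** (Scale). *A feasible $y$ with $\|y\|\le2\,\mathsf{OPT}$ can be found deterministically with $O(N)$ work and $\log^{O(1)}(2N)$ depth.*

*Proof of Theorem 3.1.* Let $U=\|y\|$ for the vector of Lemma 6.4. The matrix $UA$ has optimum at most 1. Apply Theorem 6.3 to it, where $\delta$ is the largest power of two not exceeding $\min\{\varepsilon/200,2^{-20}\}$. After scaling back, the gap is at most $100\delta U\le\varepsilon\,\mathsf{OPT}$. ∎

Corollary 3.2 is proved in Appendix D.

# Appendix

## A Missing Proofs for Section 2

*Proof of Lemma 2.1.* If $a\ge-1/2$, expanding gives $E(w;x,a)=(x-\hat x)^2/(4w)$. If $a<-1/2$, then $\hat x=0$ and
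$$E(w;x,a)=\frac{x^2}{4w}-x\Big(a+\frac12\Big).$$
This proves (a). For (b), since $\psi'$ is 2-Lipschitz,
$$E(w;x,a')-E(w;x,a)\le(\hat x-x)(a'-a)+w(a'-a)^2\le\frac{(\hat x-x)^2}{4w}+2w(a'-a)^2.$$
Now apply (a). ∎

*Proof of Lemma 2.2.* By Cauchy–Schwarz,
$$\big(S^T(y-z)\big)_j^2\le(S^Tz)_j\sum_iS_{ij}\frac{(y_i-z_i)^2}{z_i}\le8\sum_iS_{ij}D(z_i;y_i).$$
Multiply by $w_j$, sum over $j$, and use $Sw\le6\cdot\mathbb 1$. The second inequality is proved in the same way, with the constants 2 and 6 exchanged. ∎

## B Missing Proofs for Section 4

*Proof of Proposition 4.2.* Subtract the primal objective from the Lagrangian value, and use $h_i+s_i=1$. We obtain the first two sums in $C$, one term for each $j\in\Lambda$, and one term for each $i\in O$.

The term for $j\in\Lambda$ is
$$\max_{0\le x'\le1.2w_j}\big[x'a_j^0-D(w_j;x')\big]-\big[x_ja_j^0-D(w_j;x_j)\big].$$
Since $a^0_j\le0.1$, the maximizer $w_j\psi'(a_j^0)$ over all $x'\ge0$ lies in the interval. By Lemma 2.1(a), the term equals $E(w_j;x_j,a^0_j)$.

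For $i\in O$, substitute $\beta=\eta(\sigma_i-s)$. This variable ranges between $\beta_-=\eta(\sigma_i-1)$ and $\beta_+=\eta\sigma_i$. The term is
$$\max_{\beta\in[\beta_-,\beta_+]}\big[\lambda_i\beta-z_i\psi(\beta)\big]-\big[\lambda_ib_i^0-z_i\psi(b_i^0)\big].$$
The maximizer $\beta^*$ satisfies $z_i\psi'(\beta^*)=\tilde y_i$. It equals $\beta_+$ if $\lambda_i>\tilde y_i$, and $\beta_-$ if $\lambda_i<\tilde y_i$. By Lemma 2.1(a), $\tilde y_i\beta^*-z_i\psi(\beta^*)=D(z_i;\tilde y_i)$. The term therefore equals
$$E(z_i;\tilde y_i,b_i^0)+(\lambda_i-\tilde y_i)(\beta^*-b_i^0).$$
Finally, $\beta_+-b_i^0=\eta(1-h_i)$ and $b_i^0-\beta_-=\eta h_i$, which gives the third sum in $C$. Every term of $C$ is nonnegative by primal and dual feasibility. ∎

*Proof of Lemma 4.3.* A hard column has $w_j>Ku_j$, and a hard row has $z_i>Kv_i/2$. Hence
$$H:=\sum_{j\in J}d_j+\sum_{i\in I}e_i\le\frac NK\big(\|w\|+2\|z\|\big)\le\frac{10LN}K=\frac{40LN}{2^L},$$
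which proves (a).

For (b), we first remove the parts of the program that have a closed-form solution.

- If $j\in\Lambda$ has no entry in a hard row, then $x_j$ appears in no constraint. Set $x_j=w_j\psi'(\eta(1-p_j))$.
- If $i\in O$ has no entry in a hard column, set $s_i=1$ and $\lambda_i=0$.

These choices contribute nothing to $\Gamma$. Empty constraints receive multiplier zero.

Each remaining variable $x_j$ with $j\in\Lambda$, and each remaining $s_i$, has a range $[0,B]$ and a concave objective $F$. Let $r=15L/\delta$. Cut the range into $r$ equal segments, and give each segment the slope of $F$ at its right endpoint. The resulting piecewise linear function $\tilde F$, with $\tilde F(0)=F(0)$, is concave and satisfies
$$\tilde F\le F\le\tilde F+\frac Br\big(F'(0)-F'(B)\big).$$
The last term equals $0.72w_j/r$ for $f_j$ and $0.02z_i/r$ for $g_i$. These errors sum to at most $3.6L/r\le\delta/4$.

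Replace each such variable by one copy for every segment of positive slope. The copy has that slope as its objective coefficient, and it has its own constraint bounding it by $B/r$. Together with the variables $x_j$ for $j\in J$, this is a packing LP, which we take as the inner LP. Its number of nonzero entries is at most
$$2r\sum_{i\in I}e_i+(2r+1)\sum_{j\in J}d_j\le3rH\le\frac{1800L^2}{\delta\,2^L}N.$$
It can be built by prefix sums within the stated bounds.

In any feasible solution, the restriction of $x$ to $J$ is feasible for (1.1), so its norm is at most 1. Also $f_j'(0)\le0.6$ and $g_i'(0)\le0.22z_i$. The optimum of the inner LP is therefore at most
$$0.1+0.72\|w\|+0.22\|z\|\le4L.$$

Now take a feasible pair of gap at most $\delta/4$ for the inner LP. Obtain $(x,s)$ by summing the copies. Let $\eta\lambda$ be the multipliers of the constraints of Definition 4.1. Dual feasibility gives $(A^T\lambda)_j\ge1$ on $J$.

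We compare values after subtracting the constants $F(0)$. By concavity, the objective of $(x,s)$ is at least the objective in the inner LP. On the dual side, for a variable whose Lagrangian price is $\theta\ge0$,
$$\max_{0\le\xi\le B}\big[\tilde F(\xi)-\theta\xi\big]-F(0)=\frac Br\sum_{\text{segments}}(\text{slope}-\theta)_+ .$$
The right side is at most the cost of the multipliers of the constraints bounding its copies. So the Lagrangian value of $\lambda$ exceeds the dual value in the inner LP by at most $\delta/4$. Thus $\Gamma\le\delta/2$. ∎

## C Missing Proof for Section 6

*Proof of Lemma 6.4.* It suffices to find $U$ with $\mathsf{OPT}\le U\le802\,\mathsf{OPT}$. One call to the additive solver with gap $U/802$ then returns the required $y$. We find $U$ using two recursive calls to the procedure of this lemma.

Let $\kappa_j=\sum_ie_iA_{ij}$. Let $\mu$ be a median of the list in which each $\kappa_j$ appears $d_j$ times. It can be found with linear work and polylogarithmic depth [6]. Define the column sets $X_<,X_\le,X_\ge,X_>$ by comparing $\kappa_j$ with $\mu$. Each of $X_<$ and $X_>$ contains at most $N/2$ nonzero entries. Put $V_0=N/\mu$.

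The vector $(e_i/\mu)_i$ has norm $V_0$ and covers every column of $X_\ge$.

Define $\bar u_j=d_j/\mu$ for $j\in X_\le$, and $\bar u_j=0$ otherwise. Then
$$\sum_ie_i(A\bar u)_i=\sum_j\bar u_j\kappa_j\le N.$$
So the rows in $Q=\{i:(A\bar u)_i>10\}$ contain at most $N/10$ nonzero entries. Consider the packing LP
$$\max\big\{\|x\|:\ 0\le x\le\bar u,\ \ (Ax)_i\le1\text{ for }i\in Q\big\}$$
on the columns $X_\le$. Each feasible point satisfies $Ax\le10\cdot\mathbb 1$, so the optimum is at most $10\,\mathsf{OPT}$.

Columns with no entry in $Q$ are solved by inspection. The rest of this LP has at most $N/5$ nonzero entries. A first recursive call yields $\alpha,\beta\ge0$ such that
$$(A^T\alpha)_j+\beta_j\ge1\ \ (j\in X_\le),\qquad V:=\|\alpha\|+\sum_j\bar u_j\beta_j\le20\,\mathsf{OPT}.$$

*Case 1: $V\ge V_0/40$.* Then $V_0\le800\,\mathsf{OPT}$. A second recursive call covers $X_<$ at cost $V'\le2\,\mathsf{OPT}$. Take $U=V_0+V'$.

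*Case 2: $V<V_0/40$.* Let $X'=\{j\in X_\le:\beta_j>1/2\}$. Then
$$\sum_{j\in X'}d_j=\mu\sum_{j\in X'}\bar u_j\le2\mu V<N/20.$$
The vector $2\alpha$ covers $X_\le\setminus X'$ at cost at most $2V$. A second recursive call covers $X'\cup X_>$ at cost $V'\le2\,\mathsf{OPT}$. Take $U=2V+V'$.

In both cases, $U$ bounds the cost of a feasible cover and $U\le802\,\mathsf{OPT}$. The two recursive instances have total size at most $N/5+11N/20=3N/4$. The remaining work is $O(N)$, so the work over all levels is a geometric series summing to $O(N)$.

To bound the depth, stop the recursion at level $\ell=\lceil\log_{4/3}\log(2N)\rceil$, where $N$ is the original size. Treat each instance at that level as follows. Start from
$$U=\sum_j\frac1{\max_iA_{ij}},$$
which lies between the optimum of the instance and $N$ times that optimum. Call the additive solver with gap $U/4$. If it returns $\|y\|\le U/2$, set $U=\|y\|$ and repeat. Otherwise the optimum is at least $U/4$, and $U$ is good enough.

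This takes $O(\log(2N))$ calls per instance. The instances at level $\ell$ have total size at most $N/\log(2N)$, so their work is $O(N)$. The recursion has at most $2^{\ell+1}=\log^{O(1)}(2N)$ nodes, each of polylogarithmic depth. Running them one after another gives the depth bound. ∎

## D Missing Proof for Section 3

*Proof of Corollary 3.2.* For a block of size $b'\le b$, take the points $g$ of a grid of spacing $1/\lceil\sqrt{b/\varepsilon}\rceil$ on the boundary of $[-1,1]^{b'}$. There are $O_b(\varepsilon^{-(b-1)/2})$ of them. Let $P_g=gg^T/g^Tg$.

Every nonzero vector makes an angle with some $g$ whose squared cosine is at least $1-\varepsilon$. Applying this to a top eigenvector shows that every PSD block $M$ satisfies
$$\max_g\operatorname{Tr}(P_gM)\ge(1-\varepsilon)\lambda_{\max}(M).$$

Form the positive LP with one row for each pair of a block and a grid point $g$. Its entry in column $j$ is the trace of $P_g$ times that block of $A_j$. Solve this LP by Theorem 3.1, obtaining $x$ and $y$.

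Then $(1-\varepsilon)x$ is feasible for the packing SDP. The block-diagonal matrix $Y$ with blocks $\sum_gy_gP_g$ is feasible for the covering SDP, and $\operatorname{Tr}Y=\|y\|$. The two values differ by a factor $1+O(\varepsilon)$, so weak duality completes the proof. ∎
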